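\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathbf{W}}

\begin{document}

\title[Ergodicity of Weakly Damped Schr\"odinger Equations]{Ergodicity and Asymptotic Stability of Weakly Damped Schr\"odinger Equations with Degenerate White Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the damped defocusing Schr\"odinger equation on $\T^d$ with additive white-in-time noise has a unique invariant distribution, which attracts every finite-energy solution faster than any power of time. The damping may be arbitrarily weak, and it is enough to force $d+1$ Fourier modes. The result covers every odd power for $d\leqslant 2$ and the cubic equation for $d=3$.
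\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction}

The nonlinear Schr\"odinger equation with weak damping and random pumping at a few large scales is a basic model of wave turbulence. It is expected to have a single statistical steady state, however weak the damping is. For the 2D Navier--Stokes equations, the corresponding statement is the theorem of Hairer and Mattingly \cite{HM}. Their gradient estimate relies on parabolic smoothing and on moments of the Jacobian. The Schr\"odinger flow has no such smoothing. Moreover, the usual bound on its Jacobian is the exponential of a high power of the energy, which the energy estimates do not make integrable.

For white noise, Debussche and Odasso \cite{DO} proved uniqueness and mixing at every polynomial rate for the cubic equation on an interval. They force all modes up to a threshold that depends on the damping and on the size of the noise. In higher dimensions, existence of invariant measures was obtained by Ekren, Kukavica and Ziane \cite{EKZ} on $\mathbb{R}^d$, and by Brze\'zniak, Ferrario and Zanella \cite{BFZ2} on compact surfaces. Uniqueness and mixing on $\mathbb{R}^d$ were proved for large damping in \cite{BFZ1,NS}. For \emph{bounded} noise, Chen, Xiang, Zhang and Zhao \cite{CXZZ} obtained exponential mixing on the circle with localized forcing, and degenerate bounded noise is the subject of \cite{Bdd}.

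Two questions about white noise are left open by these works. Does uniqueness hold at weak damping when $d\geqslant2$? Does it hold for a set of forced modes that is independent of the damping? We answer both in the affirmative, and we know of no earlier result on either.

We use a notion and an existence criterion of Gong and Liu \cite{GL}. They showed that gradient estimates and compactness can be replaced by the \emph{eventual continuity} of the semigroup at one point, together with a lower bound on the visits to its neighborhoods. We verify eventual continuity by a coupling, in which a long-time comparison of two nearby solutions needs only averages of the \emph{logarithm} of the Jacobian.

\bigskip

We work in the following setting. Let $\T^d=(\mathbb{R}/2\pi\mathbb{Z})^d$ carry the normalized measure, and let $e_m(y)=e^{im\cdot y}$. The Sobolev spaces $H^\sigma$ of complex functions are regarded as real Hilbert spaces, with norms $\|\cdot\|_\sigma$ and $L^2$ product $\langle f,g\rangle=\mathrm{Re}\int f\bar g$. The supremum norm is $\|\cdot\|_\infty$. Consider
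\begin{equation}\label{eqNLS}
 du=\big(i\Delta u-\alpha u-i|u|^{2k}u\big)dt+d\xi,\qquad
 \xi(t)=\sum_{m\in\Z}b_me_m\big(\beta_m(t)+i\beta_m'(t)\big),
\end{equation}
where $\Z\subset\mathbb{Z}^d$ and $\beta_m,\beta'_m$ are independent real Brownian motions. Throughout the paper we assume:
\begin{enumerate}
\item[$(\mathbf{A}1)$] $\alpha>0$, and either $d\in\{1,2\}$ with $k\geqslant1$ any integer, or $d=3$ with $k=1$;
\item[$(\mathbf{A}2)$] $b_m>0$ for $m\in\Z$, and $\sum b_m^2(1+|m|^2)^3<\infty$;
\item[$(\mathbf{A}3)$] the differences $m-m'$ with $m,m'\in\Z$ generate the group $\mathbb{Z}^d$.
\end{enumerate}
For example, $\Z$ may consist of $0$ and the $d$ coordinate vectors.

The equation defines a Feller semigroup $P_t$ on $X=H^1$; see Section \ref{secSol}. Weak convergence of measures always refers to the norm topology of $X$. Put
\[ \En(x)=1+\tfrac12\|x\|_1^2+\tfrac1{2k+2}\int|x|^{2k+2}, \]
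and let $\|f\|_{\mathrm{BL}}$ be the larger of the supremum norm and the Lipschitz constant of $f:X\to\mathbb{R}$.

The main results are grouped under three headings.

\bigskip
\noindent{\bf Eventual continuity without gradient estimates}

Following \cite{GL}, a Feller kernel $P$ is \emph{eventually continuous at $z$} if, for every bounded Lipschitz $f$,
\begin{equation}\label{eqEC}
 \inf_{O}\ \sup_{x\in O}\ \limsup_{n\to\infty}|P^nf(x)-P^nf(z)|=0,
\end{equation}
where $O$ runs over the neighborhoods of $z$.

\begin{theorem}\label{thmEC}
The kernel $P_1$ is eventually continuous at every $z\in X$.
\end{theorem}

The proof has three ingredients. At high frequency, the only term of the linearized equation that can increase the $L^2$ norm is non-resonant, so any damping wins. At low frequency, a bracket argument shows that the noise reaches a dense subspace of $L^2$. This argument needs time regularity that finite-energy solutions have in $L^2$ but not in $H^1$, and we transfer the resulting contraction to $H^1$ by a mixed norm. Finally, Strichartz estimates bound the logarithm of the Jacobian by a power of the energy. Hence the rare time intervals on which we apply no control do little harm.

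\begin{remark}
Several ideas come from earlier work. Shifting the noise by an approximate right inverse of the Malliavin derivative is the method of Kuksin, Nersesyan and Shirikyan \cite{KNS}. For Gaussian noise and Jacobians without moments, a coupling that acts only on a good region appears in Punshon-Smith and Rosati \cite{PR}. Extracting brackets by quadratic variations follows Mattingly and Pardoux \cite{MP}, and saturation for the Schr\"odinger nonlinearity goes back to Sarychev \cite{Sa}. Stability of high frequencies plays a similar role in \cite{CXZZ}.
\end{remark}

\bigskip
\noindent{\bf Existence, uniqueness and asymptotic stability}

The following criterion extends a result of Szarek \cite{Sz} for equicontinuous kernels. It requires no compact set.

\begin{proposition}[{\cite[Theorem 1.6]{GL}}]\label{propGL}
Let $P$ be a Feller kernel on a Polish space and $Q^n=\frac1n\sum_{j=1}^nP^j$. Suppose that \eqref{eqEC} holds at $z$, and that $\limsup_nQ^n(z,O)>0$ for every neighborhood $O$ of $z$. Then $\{Q^n(z,\cdot)\}_{n\geqslant1}$ is tight, so $P$ has an invariant distribution.
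\end{proposition}

Using eventual continuity at the single point $z=0$, we obtain the main result.

\begin{theorem}\label{thmMain}
The semigroup $P_t$ has exactly one invariant distribution $\mu$ on $X$. It satisfies $\mu(\En^q)<\infty$ for all $q$, and $P_n(x,\cdot)\to\mu$ weakly for every $x\in X$.
\end{theorem}

\begin{remark}
If $(\mathbf{A}3)$ fails, then $\Z$ lies in a coset of a proper subgroup of $\mathbb{Z}^d$. The functions with spectrum in that coset form an invariant subspace, out of which the noise cannot move the solution. So $(\mathbf{A}3)$ is the exact condition for the bracket argument to work.
\end{remark}

\bigskip
\noindent{\bf Rate of convergence}

The coupling behind Theorem \ref{thmEC} gives bounds uniform in time, which is more than \eqref{eqEC} asks. We use this surplus to reach the rate of \cite{DO} in the present generality.

\begin{theorem}\label{thmRate}
For every $q\geqslant1$ there is $C_q$ such that, for all $x\in X$ and $t\geqslant0$,
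\[ |P_tf(x)-\mu(f)|\leqslant C_q(1+t)^{-q}\,\En(x)\,\|f\|_{\mathrm{BL}}. \]
\end{theorem}

\begin{remark}
We do not obtain an exponential rate, and we do not treat the energy-critical case $d=3$, $k=2$.
\end{remark}

Section \ref{secSol} collects estimates on solutions, and Section \ref{secLin} studies the linearized equation. Theorems \ref{thmEC}, \ref{thmMain} and \ref{thmRate} are proved in Sections \ref{secEC}, \ref{secInv} and \ref{secRate} respectively.

\section{Estimates on solutions}\label{secSol}

Write $A=i\Delta-\alpha$ and $F(u)=|u|^{2k}u$. Let $\Pi_N$ be the projection on the modes $|m|\leqslant N$, and $\Pi_N^\perp=1-\Pi_N$. Enumerate the functions $b_me_m$, $ib_me_m$ as $g_j$, so that $\xi=\sum g_jW_j$ with independent real Brownian motions $W_j$.

Let $\Omega$ be the space of continuous paths on $[0,1]$ that start at $0$ and take values in the closed span of the $g_j$ in $H^3$, with the supremum norm. Let $\W$ be the law of $\xi$ on $\Omega$. The $g_j$ are orthogonal, so each $W_j(t)$ is a bounded linear functional of $\xi(t)$. For $\xi\in\Omega$, a solution with initial value $x$ is a function satisfying
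\begin{equation}\label{eqMild}
 u(t)=\xi(t)+e^{tA}x+\int_0^te^{(t-s)A}\big(A\xi(s)-iF(u(s))\big)ds .
\end{equation}

\subsection{Pathwise estimates}
We use the Strichartz estimate of Bourgain and Demeter \cite[Theorem 2.4]{BD}. If $f=\Pi_Nf$, $p\geqslant2(d+2)/d$ and $\epsilon>0$, then
\[ \|e^{it\Delta}f\|_{L^p([0,1]\times\T^d)}\leqslant C_\epsilon N^{\frac d2-\frac{d+2}p+\epsilon}\|f\|_0 . \]
Take $p=4k+2$ if $d\leqslant2$, and $p=7/2$ if $d=3$. In all cases
\[ p>2k,\qquad p\geqslant4k-2,\qquad \tfrac d2-\tfrac2p<1,\qquad H^1\subset L^{6k}. \]
Bernstein's inequality and a dyadic sum give $\kappa\in(0,1)$ with
\[ \|e^{it\Delta}f\|_{L^p(0,1;C(\T^d))}\leqslant C\|f\|_{1-\kappa}. \]
For an interval $I=[t_0,t_1]\subset[0,1]$, put $Y_I=C(I;H^1)\cap L^p(I;C(\T^d))$, and let $Y=Y_{[0,1]}$. By Minkowski's inequality, a solution of $\partial_tw=Aw+g$ satisfies
\begin{equation}\label{eqStr}
 \|w\|_{Y_I}+N^\kappa\|\Pi_N^\perp w\|_{L^p_IL^\infty}\leqslant C\big(\|w(t_0)\|_1+\|g\|_{L^1_IH^1}\big).
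\end{equation}
With $\theta=1-2k/p>0$, the Leibniz rule and H\"older's inequality give
\begin{equation}\label{eqProd}
 \|w_1\cdots w_{2k+1}\|_{L^1_IH^1}\leqslant C|I|^\theta\prod\nolimits_l\|w_l\|_{Y_I}.
\end{equation}
For any two solutions in $Y$, Gronwall's lemma gives
\begin{equation}\label{eqL2}
 \sup_t\|u-u'\|_0\leqslant C\exp\big(C\|u\|_Y^{2k}+C\|u'\|_Y^{2k}\big)\big(\|x-x'\|_0+\|\xi-\xi'\|_\Omega\big).
\end{equation}
In particular, solutions in $Y$ are unique. If the solution exists in $Y$, define
\[ S(x,\xi)=u(1),\qquad M(x,\xi)=1+\|\xi\|_\Omega+\sup_{t\leqslant1}\|u(t)\|_1. \]
Otherwise put $M(x,\xi)=\infty$.

\begin{lemma}\label{lemLocal}
There are $C_0\geqslant\alpha$ and $r\geqslant1$ such that the following hold whenever $K=K(x,\xi):=C_0M(x,\xi)^r$ is finite.
\begin{enumerate}
\item $\|u\|_Y+\|F(u)\|_{L^1H^1}\leqslant K$.
\item On the ball of radius $e^{-K}$ around $(x,\xi)$ in $H^1\times\Omega$, the solution exists and is a $C^2$ function of the data with values in $Y$. Its first two derivatives are bounded by $e^K$.
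\item If $\|x'-x\|_1\leqslant e^{-K}$, then $\|S(x',\xi)-S(x,\xi)\|_\sigma\leqslant e^K\|x'-x\|_\sigma$ for $\sigma=0,1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut $[0,1]$ into $n\leqslant CM^{2k/\theta}$ intervals $I$ with $|I|^\theta M^{2k}$ smaller than a fixed constant. Consider on $I$ any initial value and noise of norm at most $M+1$. By \eqref{eqStr} and \eqref{eqProd}, the integral equation is given by a polynomial map that is a $\frac12$-contraction on a ball of radius $CM$ in $Y_I$. Its fixed point is a smooth function of the data, and the first two derivatives are bounded by a constant $C$.

Summing over the intervals gives (1). Composing the $n$ local maps gives (2) with bounds $C^n$, after enlarging $C$, on a ball of radius $C^{-n}$. On this ball $\|u'-u\|_Y\leqslant1$. So (3) follows from (2) and \eqref{eqL2}, after enlarging $C_0$ and $r$.
\end{proof}

The same fixed point argument shows that a solution can be continued as long as $\|u(t)\|_1$ stays bounded. Let $\Sigma_R=\{(x,\xi):M(x,\xi)\leqslant R\}$, \emph{endowed with the metric of $L^2\times\Omega$}.

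\begin{lemma}\label{lemCompact}
The map $(x,\xi)\mapsto u$ is uniformly continuous from $\Sigma_R$ to $L^p(0,1;C(\T^d))$. If $\K\subset\Omega$ is compact, then so is $\Sigma_R\cap\{\xi\in\K\}$.
\end{lemma}
\begin{proof}
Apply \eqref{eqStr} to $u-\xi$. This gives $\|\Pi_N^\perp u\|_{L^pL^\infty}\leqslant C_RN^{-\kappa}$ on $\Sigma_R$. The low modes are controlled by \eqref{eqL2}, which proves the first claim.

A sequence in $\Sigma_R\cap\{\xi\in\K\}$ has a subsequence converging in $L^2\times\Omega$. The corresponding solutions converge in $C([0,1];L^2)\cap L^p(0,1;C(\T^d))$ and are bounded in $L^\infty H^1$. The limit $u$ satisfies \eqref{eqMild} with $F(u)\in L^1H^1$, so $u\in Y$. Finally, $M\leqslant R$ for the limit by weak lower semicontinuity.
\end{proof}

\subsection{Energy estimates}

\begin{lemma}\label{lemEnergy}
For every $x\in X$, the solution of \eqref{eqNLS} is almost surely global. For $q\geqslant1$,
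\[ \E\,\En(u(t))^q\leqslant e^{-\alpha t}\En(x)^q+C_q,\qquad \E\,M(x,\xi)^q\leqslant C_q\En(x)^q. \]
If $\xi=0$, then $\En(u(t))-1\leqslant e^{-2\alpha t}(\En(x)-1)$.
\end{lemma}
\begin{proof}
Stop the solution when $\|u\|_1$ reaches a given level, apply It\^o's formula to $\En(\Pi_Nu)$, and let $N\to\infty$. The conservative terms cancel in the limit, because $\Pi_Nu\to u$ in $Y$ and hence $F(\Pi_Nu)\to F(u)$ in $L^1H^1$. The damping contributes
\[ -\alpha\Big(\|u\|_1^2+\int|u|^{2k+2}\Big)\leqslant-2\alpha(\En-1), \]
which proves the last claim.

The It\^o correction is at most $C\En^{1-1/(k+1)}$. The quadratic variation grows at rate at most $C\En^{2-1/(k+1)}$. Therefore
\[ d\En^q\leqslant(-\alpha\En^q+C_q)dt+d(\text{local martingale}). \]
Gronwall's lemma and the Burkholder--Davis--Gundy inequality give the two bounds, uniformly in the stopping level. In particular there is no blow-up.
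\end{proof}

By Lemmas \ref{lemLocal} and \ref{lemEnergy} and dominated convergence, $P_t$ is Feller. At integer times the solution is the chain $x_{n+1}=S(x_n,\xi_n)$, where the $\xi_n$ are independent with law $\W$.

\begin{lemma}\label{lemAccess}
Let $B\subset X$ be bounded and let $O$ be a neighborhood of $0$. There are $n_0\geqslant1$ and an event of probability $\eta_0>0$, depending only on $\xi_0,\dots,\xi_{n_0-1}$, on which $x_{n_0}\in O$ for every $x_0\in B$.
\end{lemma}
\begin{proof}
Without noise, $x_n\to0$ uniformly for $x_0\in B$, by Lemma \ref{lemEnergy}. Choose $n_0$ accordingly. By Lemma \ref{lemLocal}(2), $x_{n_0}$ remains in $O$ if $\|\xi_j\|_\Omega$ is small enough for all $j<n_0$. This event has positive probability.
\end{proof}

\section{The linearized equation}\label{secLin}

Along a solution $u\in Y$, consider
\[ \partial_tw=Aw-iDF(u)w,\qquad DF(u)w=Vw+Q\bar w, \]
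where $V=(k+1)|u|^{2k}$ and $Q=k|u|^{2k-2}u^2$. Both coefficients belong to $L^1(0,1;C(\T^d))$. So the equation has a propagator $J_{s,t}$ on $L^2$, and we write $J=J_{0,1}$. By Lemma \ref{lemCompact} and Duhamel's formula, $J_{s,t}$ is bounded on $\Sigma_R$. It also depends continuously on $(x,\xi)\in\Sigma_R$ in the operator norm of $L^2$, uniformly in $s\leqslant t$.

Let $\mathcal{H}$ be the space of finite sums $h=\sum g_jh_j(t)$ with $h_j\in C^1[0,1]$ real and $h_j(0)=0$. Give it the Cameron--Martin norm $\|h\|_{\mathcal H}^2=\sum\int\dot h_j^2$, which dominates a multiple of $\|h\|_\Omega$. The derivatives of $S$ are
\[ D_xS=J,\qquad D_\xi S\,h=\A h:=\int_0^1J_{s,1}\dot h(s)\,ds\quad(h\in\mathcal H). \]

\subsection{High frequencies}

\begin{lemma}\label{lemHigh}
Let $\sigma\in\{0,1\}$. Suppose that $(x^n,\xi^n)\to(x,\xi)$ in $\Sigma_R$ and that $w_0^n\to0$ weakly in $H^\sigma$. Then the propagators $J^n$ at $(x^n,\xi^n)$ satisfy
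\[ \|J^nw_0^n\|_\sigma^2\leqslant e^{-2\alpha}\|w_0^n\|_\sigma^2+o(1). \]
\end{lemma}
\begin{proof}
Put $w^n(t)=J^n_{0,t}w_0^n$.

{\bf Case $\sigma=0$.} The functions $w^n(t)$ are bounded in $L^2$ and tend weakly to $0$ for each $t$. Since $V^n$ is real,
\[ e^{2\alpha}\|w^n(1)\|_0^2=\|w_0^n\|_0^2+2\,\mathrm{Im}\int_0^1e^{2\alpha t}\int Q^n(\bar w^n)^2\,dy\,dt . \]
We show that the last integral tends to $0$. In $L^1(0,1;C(\T^d))$ we have $Q^n\to Q$, and $e^{2\alpha t}Q$ is a limit of finite sums of terms $c(t)e_l$ with $c\in C^1$. It is therefore enough to treat one such term.

Write the Fourier coefficients of $w^n$ as $e^{-i|m|^2t}a^n_m(t)$. By the equation, $a^n$ is bounded in $W^{1,1}(0,1;\ell^2)$. The integral becomes
\[ \sum_m\int_0^1c(t)\,e^{i(|m|^2+|l-m|^2)t}\,\bar a^n_m(t)\,\bar a^n_{l-m}(t)\,dt . \]
For $|m|>N$, integrate by parts in $t$. By the Cauchy--Schwarz inequality, these terms total at most $CN^{-2}$, uniformly in $n$. Each of the finitely many remaining terms tends to $0$ by dominated convergence.

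{\bf Case $\sigma=1$.} Now $w_0^n\to0$ in $L^2$, so $w^n\to0$ in $C([0,1];L^2)$. By Lemma \ref{lemLocal}(2), $w^n$ is bounded in $Y$. Then \eqref{eqStr} and \eqref{eqProd} give $\|\Pi_N^\perp w^n\|_{L^pL^\infty}\leqslant CN^{-\kappa}$. Hence $w^n\to0$ in $L^pL^\infty$.

Each spatial derivative $\partial w^n$ solves the linearized equation with the extra source $-i(w^n\partial V^n+\bar w^n\partial Q^n)$. The $L^1L^2$ norm of this source is at most
\[ C\int_0^1\|u^n\|_\infty^{2k-1}\|u^n\|_1\|w^n\|_\infty\,dt\longrightarrow0 . \]
Thus $\partial w^n(1)-J^n\partial w_0^n\to0$ in $L^2$. Apply the first case to $\partial w_0^n$ and sum over the $d$ derivatives.
\end{proof}

\subsection{Range of the Malliavin derivative}
For a function of time, write $\delta_\tau f(s)=f(s+\tau)-f(s)$, where $\tau$ runs over the negative powers of $2$. Let $\Omega_0$ be the set of $\xi\in\Omega$ that are $\frac13$-H\"older in $H^3$ and satisfy
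\begin{equation}\label{eqQV}
 \sup_\tau\frac1\tau\int_0^{1-\tau}\|\delta_\tau\xi\|_3^2\,ds<\infty,\qquad
 \lim_{\tau\to0}\frac1\tau\int_0^t\delta_\tau\xi\;\delta_\tau W_j\,ds=t\,g_j\ \text{ in }H^3,
\end{equation}
for all $j$ and all rational $t\in(0,1)$. Increments at times more than $\tau$ apart are independent, so both normalized integrals have variance $O(\tau)$. The Borel--Cantelli lemma gives $\W(\Omega_0)=1$.

If $\xi\in\Omega_0$ and $\ell:[0,1]\to(H^3)^*$ is continuous, then approximation by step functions gives
\begin{equation}\label{eqCov}
 \frac1\tau\int_0^t\ell(s)[\delta_\tau\xi(s)]\,\delta_\tau W_j(s)\,ds\longrightarrow\int_0^t\ell(s)[g_j]\,ds
\end{equation}
for the same $t$.

\begin{lemma}\label{lemDense}
If $\xi\in\Omega_0$ and $M(x,\xi)<\infty$, then $\A\mathcal H$ is dense in $L^2$.
\end{lemma}
\begin{proof}
Let $\varphi_1\in L^2$ be orthogonal to $\A\mathcal H$, and put $\varphi(s)=J_{s,1}^*\varphi_1$. Then $\varphi\in C([0,1];L^2)$ is the mild solution of
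\[ -\partial_s\varphi=A^*\varphi+(-iDF(u))^*\varphi . \]
Let $\mathcal V$ be the real vector space of trigonometric polynomials $\psi$ such that $\langle\varphi(s),\psi\rangle=0$ for all $s$. The definition of $\A$ shows that $g_j\in\mathcal V$ for all $j$. We prove in three steps that $\mathcal V$ contains every trigonometric polynomial, which gives $\varphi_1=0$.

{\bf Step 1}. Put $v=u-\xi$. We claim that, uniformly in $s$,
\begin{equation}\label{eqTime}
 \|\delta_\tau v(s)\|_0+\|\delta_\tau\varphi(s)\|_{-1}=o(\tau^{1/2}).
\end{equation}
The symbol of $\tau^{-1/2}(e^{\tau A}-1)$ is bounded by $C(1+|m|)$ and tends to $0$ for each $m$. So $\|(e^{\tau A}-1)f\|_{\sigma-1}=o(\tau^{1/2})$ uniformly on compact subsets of $H^\sigma$, and the same holds for $A^*$. The range of $v$ is compact in $H^1$, and that of $\varphi$ is compact in $L^2$.

The Duhamel terms contribute only $O(\tau)$. Indeed, $A\xi-iF(u)$ is bounded in $L^2$, and
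\[ \|(-iDF(u))^*\varphi\|_{-1}\leqslant C\big\||u|^{2k}\big\|_{L^3}\|\varphi\|_0\leqslant C, \]
because $H^1\subset L^{6k}\subset L^6$. This proves \eqref{eqTime}.

{\bf Step 2}. Let $G(u)$ be a polynomial in $u,\bar u$ of degree at most $2k$, whose coefficients are trigonometric polynomials. We claim that
\begin{equation}\label{eqDerive}
 \langle\varphi(s),G(u(s))\rangle\equiv0\quad\Longrightarrow\quad\langle\varphi(s),DG(u(s))g_j\rangle\equiv0\ \text{ for all }j.
\end{equation}
Put $\ell(s)[g]=\langle\varphi(s),DG(u(s))g\rangle$, which is continuous in $s$ with values in $(H^3)^*$. Put also
\[ \Gamma(s)=\big(1+\|u(s)\|_\infty+\|u(s+\tau)\|_\infty\big)^{2k-1}. \]
Since $p\geqslant4k-2$, the function $\Gamma$ is bounded in $L^2(0,1-\tau)$, uniformly in $\tau$. Moreover $\|G(u(s+\tau))\|_1\leqslant C\Gamma(s)$. Taking increments in the hypothesis of \eqref{eqDerive} gives
\[ 0=\langle\delta_\tau\varphi(s),G(u(s+\tau))\rangle+\langle\varphi(s),G(u(s+\tau))-G(u(s))\rangle . \]
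Insert $u(s+\tau)=u(s)+\delta_\tau\xi+\delta_\tau v$ in the second term and use Taylor's formula. We obtain
\[ \big|\ell(s)[\delta_\tau\xi]\big|\leqslant C\Gamma(s)\big(\|\delta_\tau\varphi\|_{-1}+\|\delta_\tau v\|_0+\|\delta_\tau\xi\|_\infty^2\big)=\Gamma(s)\,o(\tau^{1/2}). \]
By \eqref{eqQV}, $\delta_\tau W_j$ has norm $O(\tau^{1/2})$ in $L^2(0,1-\tau)$. So the left side of \eqref{eqCov} tends to $0$. Hence $\ell(s)[g_j]\equiv0$, as claimed.

{\bf Step 3}. Let $\psi\in\mathcal V$. Differentiating $\langle\varphi(s),\psi\rangle=0$ in time shows that
\[ G(u)=A\psi-iDF(u)\psi \]
satisfies the hypothesis of \eqref{eqDerive}. Apply \eqref{eqDerive} $2k$ times. The derivative $D^{2k}G$ does not depend on $u$, and $DF$ is homogeneous of degree $2k$. By multilinearity,
\[ iDF(g)\psi=i(k+1)|g|^{2k}\psi+ik|g|^{2k-2}g^2\bar\psi\in\mathcal V \]
for every $g$ in the real span of the $g_j$. This span is the complex span of $\{e_m\}_{m\in\Z}$. Replacing $g$ by $ig$ and adding, we get $i|g|^{2k}\psi\in\mathcal V$.

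Now take $g=e_m+\lambda ze_{m'}$ with $m,m'\in\Z$, $z\in\mathbb{C}$ and $\lambda\in\mathbb{R}$. The coefficient of $\lambda$ gives
\[ i\,\mathrm{Re}(ze_{m'-m})\,\psi\in\mathcal V . \]
Consequently $\mathbb{C}e_l\subset\mathcal V$ implies $\mathbb{C}e_{l\pm(m'-m)}\subset\mathcal V$. Since $\mathbb{C}e_l\subset\mathcal V$ for $l\in\Z$, assumption $(\mathbf{A}3)$ gives the same for all $l\in\mathbb{Z}^d$.
\end{proof}

\begin{lemma}\label{lemControl}
Let $(x_*,\xi_*)\in\Sigma_R$ with $\xi_*\in\Omega_0$. There are a neighborhood $\mathcal N$ of this point in $\Sigma_R$, a bounded finite rank operator $L:L^2\to\mathcal H$, and a constant $C$, such that at every point of $\mathcal N$ and for all $w\in H^1$,
\begin{align*}
 \|(J+\A L)w\|_0&\leqslant e^{-3\alpha/4}\|w\|_0,\\
 \|(J+\A L)w\|_1&\leqslant e^{-3\alpha/4}\|w\|_1+C\|w\|_0 .
\end{align*}
\end{lemma}
\begin{proof}
At $(x_*,\xi_*)$, Lemma \ref{lemHigh} with $\sigma=0$ gives $N$ such that $\|J\Pi_N^\perp\|<e^{-3\alpha/4}$ on $L^2$. Using Lemma \ref{lemDense} on a basis of $\Pi_NL^2$, choose $L=L\Pi_N$ so that $\|J\Pi_N+\A L\|$ is as small as we please. Then $\|J+\A L\|<e^{-3\alpha/4}$. This persists in a neighborhood by norm continuity.

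By Lemma \ref{lemLocal}(2), $\|\A Lw\|_1\leqslant C\|w\|_0$ on $\Sigma_R$. So it remains to prove the second inequality with $J$ in place of $J+\A L$. If it failed for every neighborhood and every constant, there would be $(x^n,\xi^n)\to(x_*,\xi_*)$ in $\Sigma_R$ and $w^n$ with
\[ \|w^n\|_1=1,\qquad \|J^nw^n\|_1>e^{-3\alpha/4}+n\|w^n\|_0 . \]
The $J^n$ are uniformly bounded on $H^1$, so $\|w^n\|_0\to0$. Thus $w^n\to0$ weakly in $H^1$, which contradicts Lemma \ref{lemHigh} with $\sigma=1$.
\end{proof}

\section{Eventual continuity}\label{secEC}

\subsection{Some lemmas}
Given $R$ and a compact set $\K\subset\Omega_0$, call $(x,\xi)$ \emph{good} if $M(x,\xi)\leqslant R$ and $\xi\in\K$, and \emph{bad} otherwise. Along the chain, put
\[ M_j=M(x_j,\xi_j),\qquad K_j=C_0M_j^r,\qquad \Lambda_n=2\sum_{j<n}K_j\mathbf 1_{\{(x_j,\xi_j)\text{ bad}\}} . \]

\begin{lemma}\label{lemBad}
One can choose $R$ and $\K$ so that, for every bounded $B\subset X$ and every $q$,
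\[ \sup_{x_0\in B}\Prob(\Lambda_n>\alpha n/4)\leqslant C_{B,q}\,n^{-q}. \]
\end{lemma}
\begin{proof}
By Lemma \ref{lemEnergy}, there are constants $a$ and $C_*$, independent of $B$, such that $Z_j=M_j^{r+1}+a\En(x_{j+1})^{r+1}$ satisfies
\[ \E[Z_j\mid\F_j]\leqslant a\En(x_j)^{r+1}+C_* , \]
where $\F_j$ is generated by $\xi_0,\dots,\xi_{j-1}$. Summing over $j$ gives
\[ \sum_{j<n}M_j^{r+1}\leqslant a\En(x_0)^{r+1}+C_*n+\sum_{j<n}\big(Z_j-\E[Z_j\mid\F_j]\big). \]
Every moment of $Z_j$ is bounded uniformly in $j$ and in $x_0\in B$. By Burkholder's inequality, the last sum has $2q$-th moment $O(n^q)$. Hence $\sum_{j<n}M_j^{r+1}\leqslant(C_*+1)n$ outside an event of probability $O(n^{-q})$.

Next, observe that
\[ \Lambda_n\leqslant\frac{2C_0}R\sum_{j<n}M_j^{r+1}+2C_0R^r\sum_{j<n}\mathbf 1_{\{\xi_j\notin\K\}} . \]
Choose $R$ with $2C_0(C_*+1)/R\leqslant\alpha/8$. By inner regularity, choose a compact $\K\subset\Omega_0$ with $2C_0R^r\,\W(\K^c)\leqslant\alpha/16$. By Hoeffding's inequality, the second term exceeds $\alpha n/8$ only with exponentially small probability.
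\end{proof}

Fix this choice of $R$ and $\K$. The next lemma couples one step of two chains.

\begin{lemma}\label{lemStep}
There are $\varepsilon,\rho\in(0,1)$ and $C_1$ with the following property. Put $|w|=\|w\|_0+\varepsilon\|w\|_1$. For $\|x'-x\|_1\leqslant\rho$, there is a pair $(\xi,\xi')$ with both marginals equal to $\W$, whose law is measurable in $(x,x')$, such that outside an exceptional event of probability at most $C_1|x'-x|$,
\[ |S(x',\xi')-S(x,\xi)|\leqslant
\begin{cases}
 e^{-\alpha/2}|x'-x|&\text{if $(x,\xi)$ is good},\\
 e^{K(x,\xi)}|x'-x|&\text{if }\|x'-x\|_1\leqslant e^{-K(x,\xi)}.
\end{cases} \]
\end{lemma}
\begin{proof}
{\bf Step 1}. By Lemmas \ref{lemCompact} and \ref{lemControl}, the set $\Sigma_{R+1}\cap\{\xi\in\K\}$ is covered by finitely many open balls $O_i$ of $L^2\times\Omega$, $1\leqslant i\leqslant n_*$, such that Lemma \ref{lemControl} holds on $O_i\cap\Sigma_{R+1}$ with an operator $L_i$. On this set,
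\[ |(J+\A L_i)w|\leqslant(e^{-3\alpha/4}+\varepsilon C)|w|. \]
Fix $\varepsilon$ so that this factor is smaller than $e^{-\alpha/2}$.

Put $w=x'-x$ and $h_i=L_iw$. For small $\rho$, Lemma \ref{lemLocal}(2) bounds the Taylor remainder of $S$ by $C\|w\|_1^2\leqslant C\rho\varepsilon^{-1}|w|$. Taking $\rho$ smaller still, we get
\begin{equation}\label{eqContr}
 |S(x',\xi+h_i)-S(x,\xi)|\leqslant e^{-\alpha/2}|w|\qquad\text{for }(x,\xi)\in O_i\cap\Sigma_{R+1}.
\end{equation}

{\bf Step 2}. Take Lipschitz functions $\psi_i\geqslant0$ on $L^2\times\Omega$ that vanish outside $O_i$, with $\sum\psi_i\leqslant1$ everywhere and with equality on $\Sigma_{R+1}\cap\{\xi\in\K\}$. Define
\[ \chi_i=\psi_i\cdot\min\{1,(R+1-M)_+\},\qquad \chi_0=1-\sum_{i\geqslant1}\chi_i,\qquad h_0=0 . \]
By Lemma \ref{lemLocal}(2), each $\chi_i(x,\cdot)$ is Lipschitz on $\Omega$, uniformly in $x$.

Draw $\xi$ with law $\W$, then draw an index $i$ with probability $\chi_i(x,\xi)$, and set $\tilde\xi=\xi+h_i$. If $(x,\xi)$ is good, then $i\geqslant1$. Whenever $i\geqslant1$, \eqref{eqContr} applies. When $i=0$, Lemma \ref{lemLocal}(3) applies. So both asserted bounds hold with $\tilde\xi$ in place of $\xi'$.

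{\bf Step 3}. By the Cameron--Martin theorem, $\tilde\xi$ has a density $D$ with respect to $\W$, which is jointly measurable in all variables. For $|f|\leqslant1$, the same theorem and Pinsker's inequality give
\[ \Big|\int f(\xi+h_i)\chi_i(x,\xi)\,d\W-\int f(\xi)\chi_i(x,\xi)\,d\W\Big|\leqslant\mathrm{Lip}(\chi_i(x,\cdot))\|h_i\|_\Omega+\|h_i\|_{\mathcal H}. \]
Summing over $i$, we find $\int|D-1|\,d\W\leqslant C_1\|w\|_0$.

Put $\xi'=\tilde\xi$ with probability $\min\{1,1/D(\tilde\xi)\}$. Otherwise draw $\xi'$ from the normalization of $(1-D)_+\W$. Then $\xi'$ has law $\W$. The second alternative is the exceptional event, and its probability is $\int(D-1)_+\,d\W\leqslant C_1|w|$.
\end{proof}

\subsection{Proof of Theorem \ref{thmEC}}
By a \emph{coupling} we mean two chains
\[ x_{n+1}=S(x_n,\xi_n),\qquad x'_{n+1}=S(x'_n,\xi'_n), \]
together with a filtration $\F_n$, such that $\xi_n$ and $\xi'_n$ are $\F_{n+1}$-measurable and each has conditional law $\W$ given $\F_n$. Each chain is then Markov with kernel $P_1$ with respect to $\F_n$.

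\begin{proposition}\label{propCoup}
Let $B\subset X$ be bounded and $\eta\in(0,1)$. There is $\rho'>0$ such that, for $x_0\in B$ and $\|x_0'-x_0\|_1\leqslant\rho'$, there are a coupling and a stopping time $\varrho\geqslant1$ with
\[ \Prob(\varrho<\infty)\leqslant\eta,\qquad \Prob(\varrho=n)\leqslant C_qn^{-q}\ \text{ for all }q, \]
and
\[ \|x'_n-x_n\|_1\leqslant\eta e^{-\alpha n/4}\quad\text{on }\{\varrho>n\}. \]
The constants $C_q$ do not depend on $x_0,x_0'$.
\end{proposition}
\begin{proof}
Put $w_n=x'_n-x_n$. At step $n$, use Lemma \ref{lemStep} if $\|w_n\|_1\leqslant\rho$, and take $\xi'_n=\xi_n$ otherwise. For each $n$, $\E\Lambda_n$ is bounded uniformly in $x_0\in B$. Together with Lemma \ref{lemBad}, this gives $T>0$ such that
\[ \sum_{n\geqslant1}\Prob(\Lambda_n>T+\alpha n/4)\leqslant\eta/2\qquad\text{for all }x_0\in B. \]
Let $\varrho$ be the first $n\geqslant1$ such that either $\Lambda_n>T+\alpha n/4$, or the exceptional event occurred at step $n-1$. Choose $\rho'$ so small that $\varepsilon^{-1}|w_0|e^{T+\alpha/4}\leqslant\min\{\rho,\eta\}$. We prove by induction that
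\begin{equation}\label{eqInd}
 |w_n|\leqslant|w_0|e^{\Lambda_n-\alpha n/2}\leqslant|w_0|e^{T-\alpha n/4}\qquad\text{on }\{\varrho>n\}.
\end{equation}

Assume \eqref{eqInd} for $n$, and let $\varrho>n+1$. Then $\|w_n\|_1\leqslant\rho$, so Lemma \ref{lemStep} is in use. If $(x_n,\xi_n)$ is good, $|w_n|$ is multiplied by at most $e^{-\alpha/2}$. If it is bad, then
\[ \|w_n\|_1e^{K_n}\leqslant\varepsilon^{-1}|w_0|e^{\Lambda_{n+1}-\alpha n/2}\leqslant\varepsilon^{-1}|w_0|e^{T+\alpha/4}\leqslant1 . \]
So $|w_n|$ is multiplied by at most $e^{K_n}\leqslant e^{2K_n-\alpha/2}$. In both cases \eqref{eqInd} holds for $n+1$.

The bound on $\|w_n\|_1$ follows from \eqref{eqInd}. Moreover,
\[ \Prob(\varrho=n)\leqslant\Prob(\Lambda_n>T+\alpha n/4)+C_1|w_0|e^{T-\alpha(n-1)/4}. \]
The right side is $O(n^{-q})$ by Lemma \ref{lemBad}. Its sum over $n$ is at most $\eta$ once $\rho'$ is small enough.
\end{proof}

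\begin{proof}[Proof of Theorem \ref{thmEC}]
Apply Proposition \ref{propCoup} with $B=\{z\}$. If $\|f\|_{\mathrm{BL}}\leqslant1$ and $\|x-z\|_1\leqslant\rho'$, then
\[ |P_nf(x)-P_nf(z)|\leqslant2\eta+\eta e^{-\alpha n/4}. \]
Since $\eta$ is arbitrary, \eqref{eqEC} follows.
\end{proof}

\section{Invariant distribution and asymptotic stability}\label{secInv}

For any coupling, put $U_n=\En(x_n)+\En(x'_n)$. By Lemma \ref{lemEnergy}, there is $R_0>2$ such that $\E[U_{n+1}\mid\F_n]\leqslant e^{-\alpha/2}U_n$ whenever $U_n>R_0$. Let
\[ \mathcal D=\{(x,x'):\En(x)+\En(x')\leqslant R_0\}, \]
which is a bounded set. Its entrance time $\tau_{\mathcal D}$ satisfies
\begin{equation}\label{eqReturn}
 \Prob(\tau_{\mathcal D}>n)\leqslant e^{-\alpha n/2}U_0 .
\end{equation}

Step 2 below is a version of the one-point stability criterion of \cite{GLLL}. We include the short argument.

\begin{proof}[Proof of Theorem \ref{thmMain}]
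{\bf Step 1}. By Lemma \ref{lemEnergy}, there is a bounded set $B$ with $P_n(0,B)\geqslant\frac12$ for all $n$. For a neighborhood $O$ of $0$, Lemma \ref{lemAccess} then gives $P_{n+n_0}(0,O)\geqslant\eta_0/2$ for all $n$. By Theorem \ref{thmEC} and Proposition \ref{propGL}, $P_1$ has an invariant distribution $\mu$ on $X$.

{\bf Step 2}. Fix a bounded Lipschitz $f$ and $\eta>0$. Eventual continuity at $0$ gives a neighborhood $O$ of $0$ such that
\[ \limsup_{n\to\infty}|P_nf(x)-P_nf(x')|\leqslant\eta\qquad\text{for all }x,x'\in O . \]
Start two chains at arbitrary points $x_0,x'_0$ and drive them with the same noise. By \eqref{eqReturn}, the pair visits $\mathcal D$ infinitely often. By Lemma \ref{lemAccess}, each visit is followed, $n_0$ steps later, by a visit to $O\times O$ with conditional probability at least $\eta_0$. So the entrance time $\nu$ of $O\times O$ is almost surely finite. The strong Markov property and Fatou's lemma give
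\[ \limsup_{n\to\infty}|P_nf(x_0)-P_nf(x_0')|\leqslant\E\limsup_{n\to\infty}|P_{n-\nu}f(x_\nu)-P_{n-\nu}f(x'_\nu)|\leqslant\eta . \]
Let $\eta\to0$ and integrate in $x_0'$ against $\mu$. We get $P_nf(x_0)\to\mu(f)$ for every $x_0\in X$.

{\bf Step 3}. It follows that $\mu$ is the only invariant distribution of $P_1$. Since $\mu P_t$ is also invariant for $P_1$, we have $\mu P_t=\mu$ for all $t$. Finally, weak convergence and Lemma \ref{lemEnergy} give $\mu(\En^q)\leqslant\liminf_nP_n\En^q(0)<\infty$.
\end{proof}

\section{Rate of convergence}\label{secRate}

We iterate the coupling of Proposition \ref{propCoup}, in the spirit of \cite{DO}.

\begin{proof}[Proof of Theorem \ref{thmRate}]
Define
\[ \omega(n)=\sup\big\{|P_nf(x)-P_nf(x')|:\ (x,x')\in\mathcal D,\ \|f\|_{\mathrm{BL}}\leqslant1\big\}\leqslant2 . \]

{\bf Step 1}. Take $\rho'\leqslant1$ from Proposition \ref{propCoup}, with $B$ the unit ball and $\eta=\frac12$. Let $O$ be the ball of radius $\rho'/2$ around $0$. Take $n_0,\eta_0$ from Lemma \ref{lemAccess}, for $O$ and a bounded set containing both projections of $\mathcal D$.

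From $(x_0,x_0')\in\mathcal D$, run both chains with the same noise for $n_0$ steps. If they are then both in $O$, continue with the coupling of Proposition \ref{propCoup} and put $\varrho'=n_0+\varrho$. Otherwise put $\varrho'=n_0$. From time $\varrho'$ on, use the same noise again. Let $\vartheta$ be the first time $n\geqslant\varrho'$ at which the pair is in $\mathcal D$.

By \eqref{eqReturn}, $\vartheta=\infty$ if and only if $\varrho'=\infty$, up to a null set. This event has probability at least $\eta_0/2$. On it, $\|x'_n-x_n\|_1\leqslant e^{-\alpha(n-n_0)/4}$ for $n\geqslant n_0$. Since $\sup_j\E U_j\leqslant C$, we also have
\[ \Prob(n<\vartheta<\infty)\leqslant\Prob(n/2<\varrho'<\infty)+\sum_{j\leqslant n/2}e^{-\alpha(n-j)/2}\,\E U_j\leqslant C_qn^{-q}. \]

{\bf Step 2}. Given $q$, choose $\lambda\in(0,1)$ so that $\gamma:=(1-\eta_0/2)(1-\lambda)^{-q}<1$. Split $\E[f(x_n)-f(x_n')]$ according to the events $\{\vartheta\leqslant\lambda n\}$, $\{\lambda n<\vartheta<\infty\}$ and $\{\vartheta=\infty\}$. Using the strong Markov property on the first event, we obtain
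\[ \omega(n)\leqslant(1-\eta_0/2)\max_{(1-\lambda)n\leqslant l\leqslant n}\omega(l)+Cn^{-q}. \]
Hence $a_n=\max_{1\leqslant l\leqslant n}l^q\omega(l)$ satisfies $a_n\leqslant\gamma a_n+C$. Therefore $\omega(n)\leqslant C_qn^{-q}$.

{\bf Step 3}. Let $x,x'\in X$ be arbitrary and $\|f\|_{\mathrm{BL}}\leqslant1$. Use the same noise until the pair enters $\mathcal D$. By \eqref{eqReturn} and Step 2,
\[ |P_nf(x)-P_nf(x')|\leqslant C_q(1+n)^{-q}\big(\En(x)+\En(x')\big). \]
Integrating in $x'$ against $\mu$ proves the theorem at integer times. For $t=n+s$ with $s\in[0,1]$, write $P_tf-\mu(f)=P_s(P_nf-\mu(f))$ and use $P_s\En\leqslant C\En$.
\end{proof}

\end{document}
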